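\documentclass[12pt,reqno,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ah}{\widehat A}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\cD}{\mathcal D}
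\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathsf B}
\newcommand{\cl}{\mathsf c}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Higher $\Ah$-genera of foliations]{Leafwise Positive Scalar Curvature and the Higher $\Ah$-Genera of Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C12, 53C21, 57R32; Secondary 19K56, 58J20}
\keywords{Leafwise positive scalar curvature, higher $\Ah$-genus, monodromy groupoid, weighted scalar curvature, Baum--Connes conjecture}

\begin{document}
\begin{abstract}
We show that leafwise positive scalar curvature on a closed oriented foliated manifold $(M,F)$, with $F$ or $TM$ spin, forces all higher $\Ah$-genera of the foliation to vanish. These are indexed by the rational cohomology of the classifying space $BG$ of the monodromy groupoid. Their vanishing is predicted by the Baum--Connes conjecture, and Connes proved it for the Gelfand--Fuks classes. We impose no condition on $G$, which need not be Hausdorff. Without a spin assumption, we prove that the fundamental class of $M$ vanishes rationally in $BG$. When the isotropy groups are torsion-free, the longitudinal Dirac class vanishes integrally, before assembly. The proof enlarges the leafwise metric until the classifying map has arbitrarily small Lipschitz constant, while keeping a lower bound for a weighted scalar curvature. Its main step is a deformation along all branches of a multivalued function at once.
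\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
On a closed spin manifold with scalar curvature $k^M$, the Dirac operator satisfies
\[
 D^2=\nabla^*\nabla+\frac{k^M}{4}.
\]
Positivity of $k^M$ therefore forces the $\Ah$-genus to vanish \cite{Lic63}. Gromov--Lawson \cite{GL83} and Rosenberg \cite{Ros83} conjectured that this remains true after the $\Ah$-class is multiplied by any cohomology class of the fundamental group. The conjecture was long approached through the strong Novikov conjecture, one class of groups at a time. It has now been settled by a geometric method. The first assertion below is due to OpenAI and the second to Ma, Wang, Xie, Yu and Zhu.

\begin{theorem}[\cite{OAI26,MWXYZ26}]\label{thm:groups}
Let $M$ be a closed connected oriented manifold of positive scalar curvature, with classifying map $f:M\to B\pi_1(M)$. Then $f_*[M]=0$ in rational homology. If the universal cover of $M$ is spin, then also $f_*(\Ah(TM)\cap[M])=0$.
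\end{theorem}

Now let $F\subset TM$ be an integrable subbundle of rank $n$ and codimension $k$, and put $m=n+k$ and $\nu=TM/F$. The counterpart of the fundamental group is the \emph{monodromy groupoid} $G$, whose arrows are the leafwise homotopy classes of leafwise paths. Its isotropy groups are the fundamental groups of the leaves, and it is not Hausdorff when the foliation has vanishing cycles. There is a classifying map
\[
 f:M\longrightarrow BG .
\]
The maps from $M$ to $B\pi_1(M)$, to the classifying space of the holonomy groupoid, and to Haefliger's space $B\Gamma_k$ all factor through $f$. In particular, $\nu=f^*\nu_G$ for a vector bundle $\nu_G$ on $BG$.

\begin{definition}
The \emph{higher $\Ah$-genera} of a closed oriented foliated manifold $(M,F)$ are the numbers
\[
 \ip{\Ah(F)\cup f^*x}{[M]},\qquad x\in H^*(BG;\Q).
\]
\end{definition}

Suppose that $F$ is spin and carries a metric $g^F$ whose leafwise scalar curvature $k^F$ is positive. The longitudinal Dirac operator is then invertible, and rational injectivity of the Baum--Connes assembly map \cite{BC00} would imply that all these numbers are zero. The Baum--Connes conjecture holds for amenable Hausdorff groupoids \cite{Tu99}, but it fails for some foliations \cite{HLS02}. For arbitrary foliations, Connes obtained the following part of the predicted conclusion.

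\begin{theorem}[\cite{Con86}]\label{thm:connes}
Let $M$ be closed and oriented, and let $F$ be spin with $k^F>0$. Then $\ip{\Ah(F)\cup\omega}{[M]}=0$ for every $\omega$ in the ring generated by the Pontryagin classes of $\nu$, the Chern classes of holonomy-equivariant bundles, and the Gelfand--Fuks classes.
\end{theorem}

Zhang \cite{Zha17} proved the vanishing of the $\Ah$-genus and of the $\alpha$-invariant when $TM$ is spin instead of $F$. Benameur and Heitsch \cite{BH19} treated spin foliations of enlargeable manifolds under the assumption that $G$ is Hausdorff. Su and Yi extended Zhang's method to the higher index of the ambient manifold.

\begin{theorem}[\cite{SuY25}]\label{thm:suyi}
If $M$ is closed and spin and $k^F>0$, then the Rosenberg index of $M$ is zero in $K_*(C^*\pi_1(M))$.
\end{theorem}

Theorem~\ref{thm:suyi} concerns only the part of $BG$ that is seen by $\pi_1(M)$. It yields the corresponding characteristic numbers when the strong Novikov conjecture is known for that group.

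\subsection{The main theorem}
We prove the predicted vanishing for all foliations and all classes.

\begin{theorem}\label{thm:main}
Let $(M,F)$ be a closed oriented foliated manifold that admits a metric of leafwise positive scalar curvature.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item If $F$ or $TM$ is spin, then all higher $\Ah$-genera of $(M,F)$ vanish.
\item Without any spin assumption, $f_*[M]=0$ in $H_m(BG;\Q)$.
\end{enumerate}
\end{theorem}

There is also an integral statement. If $M$ is oriented and $F$ is spin, then the total space of $\nu$ is spin. Its fundamental class determines an element
\[
 [D_F]\in\widetilde{KO}_{m+k}(\Th\nu_G),
\]
where $\Th$ denotes the Thom space. This is the topological longitudinal Dirac class. For torsion-free isotropy, the complex version of this group is the source of the assembly map of \cite{BC00,Con86}.

\begin{theorem}\label{thm:integral}
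Let $(M,F)$ be as in Theorem~\ref{thm:main}. Let $G$ be either its monodromy groupoid or its holonomy groupoid, and assume that the isotropy groups of $G$ are torsion-free. If $TM$ is spin, then $f_*[M]=0$ in $KO_m(BG)$. If $F$ is spin, then $[D_F]=0$.
\end{theorem}

Germs of increasing diffeomorphisms of the line have no torsion, so the two theorems give the following.

\begin{corollary}
Under the hypothesis of Theorem~\ref{thm:main}, every characteristic number defined by a class in $H^m(B\Gamma_k\times B\pi_1(M);\R)$ is zero. For example, the Godbillon--Vey number vanishes when $m=2k+1$. If $M$ is spin and $F$ is cooriented of codimension one, then $[M]$ maps to zero in $KO_m(B\Gamma_1^+)$.
\end{corollary}

\begin{remark}
These obstructions cannot be read off from the scalar curvature of the ambient manifold. Let $V$ be a closed spin manifold with $\ip{\Ah(TV)\cup c}{[V]}\ne0$ for a class $c$ coming from $B\pi_1(V)$. Let $(M,F)$ be the suspension of any orientation-preserving action of $\pi_1(V)$ on $S^2$. As an $S^2$-bundle, $M$ has a metric of positive scalar curvature. But the product of $c$ with the Euler class of $\nu$ gives a nonzero higher $\Ah$-genus, so $F$ has no metric with $k^F>0$.
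\end{remark}

For $F=TM$, Theorem~\ref{thm:main} recovers Theorem~\ref{thm:groups}, except that in part (1) we ask for a spin structure on $M$ rather than on its universal cover. In that case Theorem~\ref{thm:integral} is contained in \cite[Theorem~1.3]{MWXYZ26}, which also allows torsion.

\subsection{Strategy of the proof}
We cover $M$ by long, thin, immersed tubes that follow the leaves. A partition of unity on the tubes is a multivalued function on $M$, and it defines a model of the classifying map. We enlarge the leafwise metric so that such a partition of unity has arbitrarily small gradient. The tubes stay fixed, and a weighted scalar curvature stays uniformly positive. The classes coming from $BG$ are then represented by bundles of small curvature, to which the Lichnerowicz argument applies.

Enlarging a metric along the gradient of one function goes back to the use of Jang's equation by Schoen and Yau \cite{ScY81}. Three further ideas that we use are due to \cite{OAI26} and also appear in \cite{MWXYZ26}. Curvature losses are charged to the decrease of the trace of the inverse metric. The estimates depend only logarithmically on the number of functions. The Lipschitz constant is reduced in successive rounds with summable costs.

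In those papers the functions are treated one after another, on a family of copies of the universal cover, and the resulting metrics need not descend to $M$. When $G$ is not Hausdorff, the universal covers of the leaves do not form such a family. We therefore have to deform a metric on $M$ itself, along all branches of a multivalued function at once, and no order among the branches is available.

We do this in many small steps. The difficulty is to keep the step size independent of the current metric, whose curvature is not controlled. Each step begins with much weaker deformations along single-valued functions. These produce a reserve of positive curvature, which dominates the errors of the simultaneous deformation. We also let the weight be an arbitrary one-form, so that divergence terms can be removed at negligible cost. This replaces integration by parts, which is unavailable on noncompact leaves.

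\subsection{Organization of the paper}
Section~\ref{sec:setup} introduces weighted metrics and tubes, and states the contraction theorem. Section~\ref{sec:elliptic} treats deformations along one function. Section~\ref{sec:model} sets up a model equation on the tubes, and Section~\ref{sec:step} turns it into a deformation on $M$. The contraction theorem is proved in Section~\ref{sec:contraction} and applied to the classifying map in Section~\ref{sec:classifying}. Section~\ref{sec:mainproof} deduces Theorems~\ref{thm:main} and \ref{thm:integral}.

\section{Geometric setup}\label{sec:setup}
Until the end of Section~\ref{sec:contraction}, all metrics, vector fields and derivatives are taken along the leaves. An object is called \emph{smooth} if its leafwise derivatives of all orders exist and are continuous.

\subsection{Weighted metrics}
A \emph{weighted metric} is a metric $g$ together with an operator
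\[
 \Div V=\dv_gV-b(V),
\]
where $b$ is a one-form, not necessarily closed. Such an operator has the same form with respect to every other metric, so we may change $g$ and keep $\Div$ fixed. With $k_g$ the scalar curvature of $g$, put
\[
 S=k_g+2\dv_gb-|b|_g^2 .
\]
For exact $b$ this is Perelman's weighted scalar curvature \cite{Per02}. Replacing $b$ by $b+g(Y,\cdot)$ has the effect
\begin{equation}\label{eq:changeb}
 S\longmapsto S+2\Div Y-|Y|^2 .
\end{equation}

For a vector field $V$, write $\tr(\nabla V)^2$ for the trace of the square of the endomorphism $\nabla V$, and set
\begin{align*}
 \cR(V)&=\tr(\nabla V)^2-(\Div V)^2,\\
 \cQ(V)&=\cR(V)+2\Div\bigl((\Div V)V\bigr)=\tr(\nabla V)^2+(\Div V)^2+2V(\Div V).
\end{align*}

\begin{lemma}\label{lem:variation}
Let $g_t^{-1}=g^{-1}-t\sum_aV_a\otimes V_a$, with $\Div$ fixed. Then $\partial_tS=\sum_a\cQ(V_a)$, where $\cQ$ is computed with the connection of $g_t$.
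\end{lemma}
\begin{proof}
Keeping $\Div$ fixed means that $\dot b=\frac12d\tr\dot g$. The standard variation formulas for $k_g$ and $\dv_g$ then give
\[
 \dot S=\dv\dv\dot g-\ip{\Ric+2\nabla b}{\dot g}-2\ip{\dv\dot g}{b}+\ip{\dot g}{b\otimes b}.
\]
For $\dot g=V^\flat\otimes V^\flat$ this equals $\Div\bigl((\Div V)V+\nabla_VV\bigr)-(\Ric+\nabla b)(V,V)$. Now insert the Ricci identity
\[
 \Div(\nabla_VV)=V(\Div V)+\tr(\nabla V)^2+(\Ric+\nabla b)(V,V).\qedhere
\]
\end{proof}

Put $\sB(V,W)=\nabla_VW-(\Div W)V$. This expression involves no derivative of $V$. For functions $\theta$ and $\phi$, the Leibniz rule gives
\begin{align}
 \cR(\theta V)&=\theta^2\cR(V)+d(\theta^2)\bigl(\sB(V,V)\bigr),\label{eq:loc1}\\
 d\phi\bigl(\sB(V,W)-\sB(W,V)\bigr)&=\Div\bigl(W(\phi)V-V(\phi)W\bigr).\label{eq:loc2}
\end{align}
Neither identity involves curvature or the Hessian of $\theta$ or $\phi$.

\subsection{Tubes}
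Fix a metric $g^F$. Choose a finite disjoint union $\cT$ of open transversal discs, each relatively compact in a foliation chart. Choose it so that every point of $M$ is within leafwise distance one of a compact subset $\cT_0\subset\cT$.

\begin{lemma}\label{lem:tubes}
There is $C_0\geq1$, depending only on $(M,F,g^F)$ and $\cT$, such that the following exist for every $R\geq10$:
\begin{itemize}[leftmargin=2em]
\item a finite union $X=\bigsqcup_j\Sigma_j\times T_j$, with closed $n$-manifolds $\Sigma_j$ as leaves and with closed discs $T_j\subset\cT$;
\item an open set $X^\circ\subset X$ and a local diffeomorphism $\pi:X^\circ\to M$ that maps leaves into leaves;
\item compactly supported smooth functions on $X^\circ$, namely $Z^0\geq0$ and finitely many functions $\chi,\theta_a,\psi_a$ with values in $[0,1]$.
\end{itemize}
With norms taken for $\pi^*g^F$, they have these properties.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
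\item Each fiber of $\pi$ has at most $q$ points, where $2\leq q\leq e^{C_0R}$.
\item $|dZ^0|\leq C_0$, and every point of $M$ has a preimage at which $Z^0=R$.
\item $\chi=1$ near $K_0:=\supp Z^0$, and $|d\chi|\leq C_0\chi^{5/6}$.
\item $\sum_a\theta_a^2\leq1$, with equality near $\supp\chi$. Moreover $\psi_a=1$ near $\supp\theta_a$, the map $\pi$ is injective near $\supp\psi_a$, and $|d\theta_a|,|d\psi_a|\leq C_0$. No point lies in more than $C_0$ of the sets $\supp\psi_a$.
\item Each $\tilde x=(y,t)\in X^\circ$ determines an arrow $[\tilde x]\in G$ from $t$ to $\pi(\tilde x)$, which depends continuously on $\tilde x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The leaves have uniformly bounded geometry. Fix $r_0\leq1$ such that $4r_0$ is less than their injectivity radius. For $t\in\cT_0$, let $B(r)$ denote the ball of radius $r$ about a lift of $t$ in the universal cover of its leaf. Choose compact connected smooth domains $\Omega,\Omega'$ with $B(R+9)\subset\Omega\subset B(R+10)$ and $B(R+14)\subset\Omega'$, such that all loops in $\Omega$ contract in $\Omega'$.

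The universal cover has no holonomy. The covering map therefore extends to a foliated local diffeomorphism $\pi:\Omega'\times V_t\to M$, where $V_t$ is a neighborhood of $t$ in $\cT$, and $\pi$ is the inclusion of $V_t$ over the base point. Let $\{y_a\}$ be a maximal $r_0$-separated subset of $\Omega$; it has at most $e^{CR}$ elements. Shrink $V_t$ so that $\pi$ is injective on each set $\overline B(y_a,3r_0)\times V_t$, and so that lengths in all slices are within a factor two of lengths in $\Omega'$.

Cover $\cT_0$ by the interiors of small closed discs $T_j$, each contained in some $V_t$, with multiplicity bounded independently of $R$. Let $\Omega_j$ be the corresponding domain and $\Sigma_j$ its double, and let $X^\circ$ be the union of the products of the interiors of $\Omega_j$ and $T_j$. Paths in $\Omega_j$ from the base point give (v), by the choice of $\Omega'$. Suppose that $\pi(y,t)=x$. Then $t$ is within leafwise distance $CR$ of $x$, which leaves at most $e^{CR}$ choices of $(j,t)$. For each of them there is at most one $y$ in each ball $B(y_a,3r_0)$. This proves (i).

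On $\Omega_j$, take $Z^0$ equal to $R$ on $B(3)$ and supported in $B(R)$. Take $\chi$ to be the sixth power of a cutoff supported in $B(R+2)$. For $y_a\in B(R+5)$, take standard cutoffs $\theta_a$ and $\psi_a$ supported in $B(y_a,2r_0)$ and $B(y_a,3r_0)$. Finally multiply these functions by nested cutoffs on $T_j$, all equal to one on smaller discs that still cover $\cT_0$. The latter cutoffs have zero leafwise derivative, so (ii)--(iv) hold.
\end{proof}

We write $\pi_*$ for summation over the fibers of $\pi$. Objects on $M$ are pulled back to $X^\circ$ without change of notation, and objects supported in $\supp\psi_a$ are also regarded as objects on $M$. A \emph{partition of unity on the tubes} is a smooth function $\rho\geq0$, supported in $K_0$, with $\pi_*\rho=1$.

\begin{theorem}[Contraction]\label{thm:contraction}
Let $\kappa<\min k^F$. If $R$ is sufficiently large, then for every $\varepsilon>0$ there are a weighted metric on $F$ with $g\geq g^F$ and a partition of unity $\rho$ on the tubes such that
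\[
 S\geq\kappa,\qquad \pi_*|d\rho|_g\leq\varepsilon .
\]
\end{theorem}

It is essential that $R$ does not depend on $\varepsilon$, because we assume no bound on the growth of the classes in $H^*(BG;\Q)$.

\section{Deformation along one function}\label{sec:elliptic}
This section collects what we need about single-valued functions. A \emph{flux} is a function $\sigma$ on $[0,\infty)$ such that $\sigma'>0$ and $\sigma(p)/p$ is a smooth function of $p^2$. Given a function $z$, we write
\[
 p=|dz|,\qquad e=\nabla z/p,\qquad \xi=\sigma(p)e,\qquad s=|\xi|.
\]
The field $\xi$ is smooth, and we set $e=0$ where $p=0$. In an orthonormal frame with $e_1=e$, we have $\ip{\nabla_{e_j}\xi}{e_i}=a_iz_{ij}$. Here $z_{ij}$ is the Hessian, $a_1=\sigma'(p)$, and $a_i=\sigma(p)/p$ for $i>1$. Hence
\begin{equation}\label{eq:trace}
 \tr(\nabla\xi)^2=\sum_{i,j}a_ia_jz_{ij}^2\geq e(s)^2 .
\end{equation}

\subsection{Solvability}
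\begin{proposition}\label{prop:solve}
Consider $M$ or $X$, with a weighted metric and a flux. Let $H(x,z,s)$ be a smooth function of $(x,z,s^2)$ with $\partial_zH>0$. Suppose that $\pm H(x,\pm B,0)>0$ for some $B>0$, and that
\[
 \partial_zH\geq c(1+s),\qquad |d_xH|\leq C(1+s)
\]
for $|z|\leq B$ and all $s$ in the range of $\sigma$, where $c>0$. Then the equation $\Div\xi=H(x,z,s)$ has a smooth solution with $|z|\leq B$.
\end{proposition}
\begin{proof}
Let $\mathcal C^{j,\alpha}$ be the Banach space of continuous functions that are uniformly $C^{j,\alpha}$ on plaques. By interpolation, their leafwise derivatives up to order $j$ are continuous.

We first note that a linear leafwise elliptic operator $\mathcal C^{2,\alpha}\to\mathcal C^{0,\alpha}$ is invertible if its coefficients lie in $\mathcal C^{0,\alpha}$ and its zeroth-order coefficient is negative. On the universal cover of a leaf, exhaustion and the maximum principle in bounded geometry give a unique bounded solution. It satisfies uniform Schauder estimates, and it descends to the leaf by uniqueness. If $x_i\to x$, transport the solutions on the leaves through $x_i$ to larger and larger domains in the universal cover of the leaf through $x$. They subconverge to a bounded solution there, so uniqueness also gives continuity.

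Now use the continuity method with $H_t=tH+(1-t)z\sqrt{1+s^2}$, starting from $z=0$. Openness follows from the linear result. The function $z$ attains its extrema on the compact space, so $|z|\leq B$. Differentiate the equation along $\nabla z$ at a maximum point of $p$. The terms containing $dp$ vanish there, and the Ricci identity gives
\[
 p^2\partial_zH_t+d_xH_t(\nabla z)\leq-(\Ric+\nabla b)(\nabla z,\xi)\leq Csp .
\]
Thus $p$ is bounded and the equation is uniformly elliptic. The interior estimates of \cite[Chapters~6 and~13]{GT01} bound all leafwise derivatives. The linearized equation bounds $\partial_tz$ uniformly, so limits of solutions are again continuous. This gives closedness.
\end{proof}

\subsection{The graph deformation}
\begin{lemma}\label{lem:graph}
Let $\sigma<1$ be a flux such that $\ell(p)=p\sqrt{1-\sigma(p)^2}$ has positive derivative. For a smooth function $z$, put $g_t^{-1}=g^{-1}-t\,\xi\otimes\xi$, and keep $\Div$ fixed. Then $|dz|_{g_1}=\ell(p)$. Passing from $g$ to $g_1$ adds to $S$ the quantity
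\[
 (\Div\xi)^2+2\xi(\Div\xi)+\Theta,\qquad
 \Theta=\int_0^1\tr(\nabla^{g_t}\xi)^2\,dt\geq e(s)^2 .
\]
\end{lemma}
\begin{proof}
The formula follows from Lemma~\ref{lem:variation}. Both
\[
 |dz|_{g_t}=\sqrt{(1-t)p^2+t\ell(p)^2}
 \quad\text{and}\quad
 |\xi|_{g_t}=s/\sqrt{1-ts^2}
\]
have positive derivative in $p$. So $\xi$ is given by a flux for the metric $g_t$ as well, with unit vector $\sqrt{1-ts^2}\,e$. By \eqref{eq:trace}, the integrand is at least $(1-ts^2)^{-2}e(s)^2$.
\end{proof}

The next lemma converts a curvature reserve into a pointwise Lipschitz bound. It needs an exponent larger than two.

\begin{lemma}\label{lem:cleanup}
There is an absolute constant $C_1\geq1$ with the following property. Let a weighted metric on $F$, a smooth function $U$ on $M$, and numbers $L_1\geq1$ and $\eta>0$ be given. Then there are $g'\geq g$ and a smooth function $U'$ such that
\[
 |U'-U|\leq\tfrac14,\qquad |dU'|_{g'}\leq3L_1,\qquad
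 S'\geq S-\eta-C_1(|dU|_g-L_1)_+^{5/2}.
\]
\end{lemma}
\begin{proof}
Let $\ell_0\leq3L_1$ be smooth and concave, with $\ell_0'>0$ and $\ell_0(t)=t$ on $[0,2L_1]$. For small $\tau>0$, define $\sigma$ through $\ell(p)=\ell_0\bigl(p/\sqrt{1+\tau^2p^2}\bigr)$. This flux satisfies the hypotheses of Lemma~\ref{lem:graph}, and $\sigma\leq2L_1\tau$ on $[0,2L_1]$.

Choose an absolute constant $C$ so that the odd solution of $E'=C(1+E^2)^{3/5}$ blows up before time $\frac14$. Let $\xi_U$ be the field associated with $U$. Once $E$ exceeds $\sup|\Div\xi_U|$, continue it to an odd function on $\R$ with $0<E'\leq C(1+E^2)^{3/5}$. Let $U'=z$ solve $\Div\xi=E(z-U)$. Comparison at the extrema of $z-U$ gives $|z-U|\leq\frac14$.

Put $t=s(|dU|-p)_+$. By Lemma~\ref{lem:graph} and Young's inequality,
\[
 S'-S\geq E^2-2E't\geq-C'(t+t^{5/2})
\]
with $C'$ absolute. Where $p\geq2L_1$, we have $t+t^{5/2}\leq2(|dU|-L_1)_+^{5/2}$. Elsewhere $t\leq2L_1\tau\sup|dU|$, and the loss is at most $\eta$ for small $\tau$.
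\end{proof}

\section{The model equation on the tubes}\label{sec:model}
Our next aim is to halve the Lipschitz constant of a function on the tubes. In this section we choose an equation for that purpose. We show that the field $\xi$ associated with a solution has $\cQ(\chi\xi)$ nearly nonnegative, up to a divergence.

\subsection{Choice of the equation}
Fix the tubes, and put
\[
 L=100C_0^2,\qquad \Lambda=8C_0C_1,\qquad \Phi(t)=(t-2)_+^{5/2}.
\]
In this section and the next we also fix $\epsilon\in(0,\frac12]$, a metric $g_0\geq g^F$ on $F$, and a smooth function $Z\geq0$ supported in $K_0$ with $|dZ|_{g_0}\leq L$. Let
\begin{equation}\label{eq:D}
 B=1+\sup Z,\qquad \lambda=\sqrt{2\Lambda/\epsilon},\qquad
 D=C_2\sqrt{\epsilon^{-1}\log(q/\epsilon)} .
\end{equation}
The constant $C_2\geq1$ will depend only on $C_0$. Two small numbers $\omega_0$ and $\lambda_0$ will be chosen after it, in that order.

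We use the following smooth auxiliary functions.
\begin{itemize}[leftmargin=2em]
\item $\sigma$ is a flux such that $\sigma(p)/p$ is nondecreasing, equals $\lambda_0$ for $p\leq1$, and equals $\lambda$ for $p\geq2$.
\item $\vartheta$ is odd, equals the identity on $[-D,D]$, is constant on $[2D,\infty)$, and satisfies $0\leq\vartheta'\leq1$.
\item $\varphi$ vanishes on $(-\infty,5LD]$ and satisfies $0\leq\varphi'\leq1$ and $\varphi(t)\geq t-6LD$. We put $Z_1=\varphi(Z)$.
\item $\omega\in[\omega_0,1]$ is a function of $Z$. It equals $\omega_0$ where $Z=0$, equals $1$ where $Z\geq5LD$, and satisfies $|d\omega|_{g_0}\leq1/(4D)$.
\end{itemize}
For $x\in X$ and $z\in\R$, set
\[
 y=\frac{z-Z_1}{\omega},\qquad v=\vartheta(y),\qquad
 \beta=\epsilon(z-Z_1+v),\qquad E=\frac{\epsilon}{3q}\,v\exp\Bigl(\frac{\epsilon v^2}{4L}\Bigr).
\]
The model equation is
\begin{equation}\label{eq:model}
 \Div\xi=h(x,z,s):=\beta\langle s\rangle+E,\qquad \langle s\rangle=\sqrt{s^2+\lambda_0^2}.
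\end{equation}
The term $E$ pulls $z$ toward $Z_1$. The term containing $\beta$ pays for the Gaussian growth of $E$, and this growth accounts for the square root in \eqref{eq:D}. The factor $\omega$ will allow us to cut off by $\chi$.

The quantities $\beta$, $v$ and $E$ have the sign of $z-Z_1$. By distinguishing the cases $\epsilon v^2\leq2L$ and $\epsilon v^2\geq2L$, we find
\begin{equation}\label{eq:Egrowth}
 0<dE/dv\leq\frac{4\epsilon}{3q}+\frac{\beta E}{L}.
\end{equation}
For $|z|\leq B$ and any metric $g\geq g_0$, we also have
\begin{equation}\label{eq:structure}
 \partial_zh\geq c(1+s),\qquad |h|+|d_xh|+\partial_zh\leq C(1+s),\qquad |\partial_sh|\leq C,
\end{equation}
with positive constants independent of $g$.

\subsection{The pointwise inequality}
For any function $z$, write $h=h(x,z,s)$ and define
\begin{align*}
 \cl(z)&=Z_1+\vartheta(z-Z_1),\\
 \cJ(z)&=\tr(\nabla(\chi\xi))^2+\chi^2h^2+2\chi\,\xi(\chi h)-2\xi(\chi)^2 .
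\end{align*}
Thus $\cl(z)$ is a truncation of $z$ that lies within $2D$ of $Z_1$. The expression $\cJ$ does not involve $\Div$. It arises from the identity
\begin{equation}\label{eq:J}
 \begin{split}
 \cR(\chi\xi)+2\Div(\chi^2h\xi)
 ={}&\tr(\nabla(\chi\xi))^2+\chi^2h^2+2\chi\,\xi(\chi h)\\
 &-\bigl(\chi(\Div\xi-h)+\xi(\chi)\bigr)^2,
 \end{split}
\end{equation}
which holds for every vector field $\xi$ and every function $h$. The right side is at least $\cJ-2(\Div\xi-h)^2$.

\begin{lemma}\label{lem:model}
The numbers $C_2,\omega_0,\lambda_0$ can be chosen so that the following holds. For every metric $g\geq g_0$ and every smooth function $z$ on $X^\circ$ with $|z|\leq B$,
\[
 \cJ(z)\geq\chi^2\Bigl(\Lambda\,\Phi(|d\,\cl(z)|_g)-10\epsilon L^2|\xi|_{g_0}^2\Bigr)-\frac{3\epsilon}{q}.
\]
\end{lemma}
\begin{proof}
We write $o(1)$ for terms that tend to zero with $\lambda_0$, uniformly in $g$ and $z$. In the frame used for \eqref{eq:trace} we have $a_1\geq a_j$. Completing squares gives
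\[
 \tr(\nabla(\chi\xi))^2
 \geq e(\chi s)^2+2\sum_{j>1}\bigl(\chi^2a_1a_jz_{1j}^2+\chi s\,a_jz_{1j}\,e_j(\chi)\bigr)
 \geq e(\chi s)^2-s^2|d\chi|^2 .
\]
Next, $e(\chi\langle s\rangle)=\langle s\rangle^{-1}\bigl(s\,e(\chi s)+\lambda_0^2\,e(\chi)\bigr)$, and so
\[
 e(\chi s)^2+2\chi s\beta\,e(\chi\langle s\rangle)\geq-\chi^2\beta^2s^2-o(1).
\]
We also have $h^2\geq\beta^2s^2+2s\beta E+E^2$ and $2\chi sE\,e(\chi)\geq-\frac12\chi^2E^2-2s^2|d\chi|^2$. Together these give
\begin{equation}\label{eq:J1}
 \cJ\geq\chi^2\Bigl(2s\langle s\rangle e(\beta)+2s\,e(E)+2s\beta E+\tfrac12E^2\Bigr)-5s^2|d\chi|^2-o(1).
\end{equation}
If $p\leq1$, then $s\leq\lambda_0$, and \eqref{eq:J1} yields $\cJ\geq\frac12\chi^2E^2-o(1)$.

Suppose that $p\geq1$, and put $r=|e(Z_1)|\leq L$. We have
\[
 e(v)=\omega^{-1}\vartheta'(y)\bigl(p-e(Z_1)-y\,e(\omega)\bigr).
\]
At each point either $\omega=1$ and $d\omega=0$, or $dZ_1=0$. Moreover $|y\,e(\omega)|\leq\frac12$ wherever $\vartheta'(y)\ne0$. Hence $e(v)\geq-(r-p)_+$, and
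\[
 e(\beta)\geq\epsilon\bigl(p-r-(r-p)_+\bigr)\geq\epsilon\bigl(p/2-4r^2\,1_{\{p\leq2r\}}\bigr).
\]
In the last step we used that $2r\geq1$ when $p\leq2r$. By \eqref{eq:Egrowth},
\[
 2s\,e(E)+2s\beta E\geq-\frac{8\epsilon}{3q}\,sr\geq-2\epsilon s^2r^2-\frac\epsilon q .
\]
Since $sr=|\xi(Z_1)|\leq L|\xi|_{g_0}$, we obtain
\begin{equation}\label{eq:J2}
 \cJ\geq\chi^2\Bigl(\epsilon s^2p+\tfrac12E^2-10\epsilon L^2|\xi|^2_{g_0}\Bigr)-\frac\epsilon q-5s^2|d\chi|^2-o(1).
\end{equation}

It remains to absorb the term containing $d\chi$. From $s\leq\lambda p$ and $|d\chi|\leq C_0\chi^{5/6}$ we get, for every $\gamma>0$,
\[
 5s^2|d\chi|^2\leq\gamma\chi^2s^2p+C\lambda^2\gamma^{-2}\chi ,
\]
where $C$ depends only on $C_0$. Let $E_D$ be the value of $E$ at $v=D$. Where $|y|\geq D$, take $\gamma=\epsilon/2$. The last term is then at most $\frac14\chi^2E^2+C\lambda^4\epsilon^{-4}E_D^{-2}$. By \eqref{eq:D} we can choose $C_2$, depending only on $C_0$, so that
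\[
 C\lambda^4\epsilon^{-4}E_D^{-2}\leq\epsilon/q,\qquad E_D^2\geq4\Lambda L^3 .
\]
Where $|y|\leq D$ and $d\chi\ne0$, we have $r=0$ and $e(v)=p/\omega_0$. There \eqref{eq:J2} holds with the additional term $2\epsilon\chi^2s^2p/\omega_0$ on the right. Take $\gamma=2\epsilon/\omega_0$, with $\omega_0$ so small that $C\lambda^2\gamma^{-2}\leq\epsilon/q$. Finally choose $\lambda_0$ so that the terms $o(1)$ are at most $\epsilon/q$.

In all cases we now have
\[
 \cJ\geq\chi^2\Bigl(\Lambda p^3\,1_{\{p\geq2\}}+\Lambda L^3\,1_{\{|y|\geq D\}}-10\epsilon L^2|\xi|^2_{g_0}\Bigr)-\frac{3\epsilon}{q}.
\]
The form $d\,\cl(z)$ is a convex combination of $dz$ and $dZ_1$, and it equals $dz$ where $|y|<D$. The lemma follows.
\end{proof}

\section{Simultaneous deformation along all branches}\label{sec:step}
Lemmas~\ref{lem:variation} and \ref{lem:model} suggest subtracting a small multiple of $\pi_*(\chi^2\xi\otimes\xi)$ from $g^{-1}$, where $z$ solves \eqref{eq:model}. The admissible multiple would depend on the derivatives of $z$, which we cannot bound. The following proposition achieves the same effect with a uniform step size.

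\begin{proposition}\label{prop:step}
There is $\delta_0>0$, depending only on the data of Section~\ref{sec:model}, with the following property. Let $0<\delta\leq\delta_0$, and let any weighted metric on $F$ with $g\geq g_0$ be given. Then there are a weighted metric with $g''\geq g$ and a smooth function $z^*$ on $X^\circ$ such that $|z^*-Z_1|\leq2D$ and
\[
 S''\geq S+\delta\Bigl(\tfrac14\Lambda\,\pi_*\bigl(1_{K_0}\Phi(|dz^*|_{g''})\bigr)-4\epsilon\Bigr)
 -10\epsilon L^2\bigl(\tr_gg_0-\tr_{g''}g_0\bigr).
\]
\end{proposition}
\begin{proof}
We first choose a large number $\mu$, and then $\delta_0$. Constants $c,C>0$ depend only on the data of Section~\ref{sec:model}. Constants $C'$, and the bounds implicit in $O'(\cdot)$, may also depend on $\mu$. None of them depends on $\delta$ or on the given weighted metric. Put $p_0=\mu^{20}$. Choose $p_1$ and a smooth function $\zeta_0:[0,\infty)\to[0,1]$, supported in $[0,p_1)$, with
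\[
 \zeta_0=1\ \text{ on }[0,p_0],\qquad |t\,\zeta_0'(t)|\leq1/p_0 .
\]

\emph{Step 1: the model solution.}
Extend the pulled-back weighted metric from a neighborhood of $\bigcup_a\supp\psi_a$ to $X$. Proposition~\ref{prop:solve} gives a solution $z$ of \eqref{eq:model} with $|z|\leq B$. On $M$, put
\[
 \cE=1+\sum_a\psi_a^2|dz|^2,\qquad Y_0=\sum_a\psi_a^2z\,\xi .
\]
We have $cp\leq s\leq Cp$ and $\Div(z\xi)=sp+zh$. With \eqref{eq:structure}, this gives $\Div Y_0\geq c\cE-C$ and $|Y_0|^2\leq C\cE$. Apply \eqref{eq:changeb} with $Y=\delta\mu^{-1}Y_0$, and call the new operator $\Div'$. This increases $S$ by at least $\delta\mu^{-1}(c\cE-C)$. On each set $\{\psi_a=1\}$,
\begin{equation}\label{eq:perturbed}
 \Div'\xi=h(x,z,s)+O'(\delta\cE).
\end{equation}

\emph{Step 2: a reserve of curvature.}
Let $\tau^2=\delta\mu^{-3}$ and $\tilde\sigma=\sigma/\sqrt{1+\tau^2\sigma^2}$. The function $p\sigma'-\sigma$ has compact support, so $\ell(p)=p/\sqrt{1+\tau^2\sigma(p)^2}$ has positive derivative for small $\delta$. Thus Lemma~\ref{lem:graph} applies to the flux $\tau\tilde\sigma$. The function
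\[
 h_a(x,t,s)=\psi_a\,h(x,t,s)+(1-\psi_a)\,t\sqrt{1+s^2}
\]
is defined for $x\in M$ and satisfies \eqref{eq:structure}.

Number the indices $a=1,2,\ldots$, and put $g^{(0)}=g$. Given $g^{(a-1)}$, use Proposition~\ref{prop:solve} on $M$ to solve
\begin{equation}\label{eq:za}
 \Div'\xi_a=H_a:=h_a(x,z_a,s_a)+\mu(z_a-\psi_az),\qquad |z_a|\leq B .
\end{equation}
Here $p_a,e_a,\xi_a,s_a$ are associated with $z_a$, the metric $g^{(a-1)}$ and the flux $\tilde\sigma$. Define $g^{(a)}$ by subtracting $\tau^2\xi_a\otimes\xi_a$ from the inverse metric. By Lemma~\ref{lem:graph}, this increases $S$ by at least $\Theta_a+2\tau^2\xi_a(H_a)$, where $\Theta_a\geq\tau^2e_a(s_a)^2$. By \eqref{eq:structure},
\[
 \xi_a(H_a)\geq cs_a^2p_a-Cs_a(1+s_a)-Cs_a|e_a(s_a)|+\mu s_a\bigl(p_a-|d(\psi_az)|\bigr).
\]
Since $c\,\ell(p_a)\leq s_a\leq Cp_a$, the increase is at least
\begin{equation}\label{eq:gaina}
 \tfrac12\Theta_a+\tau^2\bigl(c\,\ell(p_a)^3-C\mu\cE\bigr).
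\end{equation}

Let $g'$ be the last of the metrics $g^{(a)}$. Put
\[
 P=\Bigl(1+\sum_a\ell(p_a)^2\Bigr)^{1/2},\qquad \zeta=\zeta_0(P),\qquad M_1=\{P\leq p_1\}.
\]
Then $|dz_a|_{g'}\leq P$ everywhere. Let $\cH^2=\sum_a|\nabla^2z_a|^2$ on $M_1$, and let $\cH=0$ elsewhere. Here and below, connections and norms without a subscript refer to $g$.

On $M_1$ we have $p_a\leq2p_1$ for small $\delta$. Since $g^{(a)}=g^{(a-1)}+\tau^2(\sigma(p_a)/p_a)^2\,dz_a\otimes dz_a$, induction on $a$ gives
\begin{equation}\label{eq:close}
 g^{(a)}-g=O'(\delta),\qquad \nabla g^{(a)}=O'(\delta\cH)\qquad\text{on }M_1 .
\end{equation}
The same bounds hold for the intermediate metrics in Lemma~\ref{lem:graph}. For small $\delta$, \eqref{eq:trace} therefore gives $\sum_a\Theta_a\geq c\tau^2\cH^2$. On $M_1$ we also have
\begin{equation}\label{eq:sizes}
 |\xi_a|\leq CP,\qquad |\nabla\xi_a|\leq C\cH,\qquad |\Div'\xi_a|\leq C(P+\mu),\qquad P|d\zeta|\leq C\cH/p_0 .
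\end{equation}
Add \eqref{eq:gaina} over $a$ to the gain from Step~1. For large $\mu$, the weighted metric $(g',\Div')$ satisfies
\begin{equation}\label{eq:reserve}
 S'\geq S+c\,\delta\mu^{-3}\cW-C\delta\mu^{-1},\qquad \cW:=\cE+P^3+\cH^2 .
\end{equation}

Call a function \emph{negligible} if its absolute value is at most $C\mu^{-4}\cW$. Every term $O'(\delta\cW)$ is negligible once $\delta$ is small. For functions on $X^\circ$, we write $u_1\succeq u_2$ if
\[
 u_1\geq u_2+\Div'Y+(\text{a negligible function}),
\]
where $Y$ is smooth, has compact support in $\pi^{-1}(M_1)$, and satisfies $|Y|^2\leq C'\cW$.

\emph{Step 3: the local solutions nearly agree.}
On $X^\circ$, put
\[
 \cD^2=\sum_a1_{\supp\theta_a}\bigl(|\xi_a-\xi|^2+(z_a-z)^2\bigr).
\]
We claim that
\begin{equation}\label{eq:agree}
 0\succeq\mu^{20}\zeta^2\cD^2 .
\end{equation}
The map $dz\mapsto\xi$ defined by $g$ and $\sigma$ is Lipschitz and uniformly monotone. By \eqref{eq:close}, its value at $dz_a$ differs from $\xi_a$ by $O'(\delta)$ on $M_1$. The function $h$ is increasing in $z$ and Lipschitz in $s$. Subtracting \eqref{eq:perturbed} from \eqref{eq:za}, we find for large $\mu$ that
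\[
 \Div'\bigl((z_a-z)(\xi_a-\xi)\bigr)\geq c|\xi_a-\xi|^2+\tfrac12\mu(z_a-z)^2-C'\delta\cE
\]
at the points of $\{\psi_a=1\}$ that lie over $M_1$.

Fix a cutoff $\phi_a$ that is supported in $\{\psi_a=1\}$ and equals one on $\supp\theta_a$. Put $w=\zeta\phi_a^{30}$. The divergence of $w^2(z_a-z)(\xi_a-\xi)$ is at least
\[
 w^2\Bigl(\tfrac12c|\xi_a-\xi|^2+\tfrac12\mu(z_a-z)^2\Bigr)-C|dw|^2(z_a-z)^2-C'\delta\cE .
\]
Young's inequality and \eqref{eq:sizes} give $C|dw|^2\leq\frac14\mu w^2+C\mu^{-29}+C\cH^2/p_0^2$. Since $|z_a-z|\leq2B$, multiplying by $C\mu^{20}$ and summing over $a$ proves \eqref{eq:agree}.

\emph{Step 4: the simultaneous deformation.}
Put $V_a=\zeta\chi\xi_a$. The fields $\theta_aV_a$ may be regarded as fields on $M$, and they are bounded by $C'$. Define
\[
 (g'')^{-1}=(g')^{-1}-\delta\sum_a\theta_aV_a\otimes\theta_aV_a,\qquad
 z^*=\sum_a\theta_a^2\,\cl(z_a).
\]
Then $|z^*-Z_1|\leq2D$. On $M_1$, the connections of all metrics on the segment from $(g')^{-1}$ to $(g'')^{-1}$ differ from $\nabla$ by $O'(\delta(1+\cH))$. By Lemma~\ref{lem:variation}, passing from $g'$ to $g''$ adds
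\begin{equation}\label{eq:increment}
 \delta\Bigl(\pi_*\sum_a\cQ(\theta_aV_a)+O'(\delta\cW)\Bigr)
\end{equation}
to the curvature. From now on $\cQ$, $\cR$ and $\sB$ are formed with $\nabla$ and $\Div'$.

\emph{Step 5: cancellation of the cutoff terms.}
By \eqref{eq:sizes}, $\cQ(\theta_aV_a)\succeq\cR(\theta_aV_a)$. By \eqref{eq:loc1},
\[
 \sum_a\cR(\theta_aV_a)=\sum_a\theta_a^2\cR(V_a)+\sum_ad(\theta_a^2)\bigl(\sB(V_a,V_a)\bigr).
\]
The terms of the last sum are not small individually. Put $\bar V=\sum_a\theta_a^2V_a$ and $W_a=V_a-\bar V$, so that $|W_a|\leq C\zeta\cD$ on $\supp\theta_a$. Since $\sum_ad(\theta_a^2)=0$ near $\supp\chi$, we may replace $\sB(V_a,V_a)$ by
\[
 \sB(V_a,V_a)-\sB(\bar V,\bar V)=\sB(W_a,V_a)+\sB(\bar V,W_a).
\]
By \eqref{eq:loc2}, we may then replace $\sB(\bar V,W_a)$ by $\sB(W_a,\bar V)$, at the cost of an admissible divergence. No derivative now falls on $W_a$. By \eqref{eq:sizes}, what remains is bounded by
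\[
 C\zeta\cD(\cH+P+\mu)\leq\mu^{10}\zeta^2\cD^2+C\mu^{-8}\cW .
\]
Also $\cR(V_a)-\zeta^2\cR(\chi\xi_a)$ is negligible, by \eqref{eq:loc1} and \eqref{eq:sizes}.

Write $\hat h_a=h(x,z_a,s_a)$, and add the divergence of $2\sum_a\zeta^2\theta_a^2\chi^2\hat h_a\xi_a$. The terms containing $d\zeta$ are negligible. For the terms containing $d(\theta_a^2)$, use $\sum_ad(\theta_a^2)=0$ and \eqref{eq:structure} again. Up to $O'(\delta)$, they are bounded by
\[
 C\zeta^2P^2\min(\cD,1)\leq\mu^{-4}P^3+C\mu^8\zeta^2\cD^2 .
\]
We arrive at
\[
 \sum_a\cQ(\theta_aV_a)\succeq\zeta^2\sum_a\theta_a^2\Bigl(\cR(\chi\xi_a)+2\Div'(\chi^2\hat h_a\xi_a)\Bigr)-C\mu^{10}\zeta^2\cD^2 .
\]
On $\supp\theta_a$ we have $\Div'\xi_a-\hat h_a=\mu(z_a-z)$. By \eqref{eq:J} and \eqref{eq:close}, the expression in parentheses is at least $\cJ(z_a)-2\mu^2\cD^2-C'\delta\cW$, where $\cJ$ is formed with $g$ and $\sigma$. Adding \eqref{eq:agree} gives
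\begin{equation}\label{eq:Q}
 \sum_a\cQ(\theta_aV_a)\succeq\zeta^2\sum_a\theta_a^2\cJ(z_a)+\mu\,\zeta^2\cD^2 .
\end{equation}

\emph{Step 6: conclusion.}
On $K_0$ we have $dz^*=\sum_a\theta_a^2\,d\,\cl(z_a)+\sum_a(\cl(z_a)-\cl(z))\,d(\theta_a^2)$. Convexity of $\Phi$ and the bound $|z_a-z|\leq2B$ give
\[
 \Phi(|dz^*|_{g''})\leq4\sum_a\theta_a^2\,\Phi(|d\,\cl(z_a)|_g)+C\cD^2 .
\]
Moreover $(1-\zeta^2)\Phi(|dz^*|_{g''})\leq CP^{5/2}1_{\{P\geq p_0\}}$ is negligible. Lemma~\ref{lem:model} and \eqref{eq:Q} now yield
\[
 \sum_a\cQ(\theta_aV_a)\succeq\tfrac14\Lambda\,1_{K_0}\Phi(|dz^*|_{g''})-10\epsilon L^2\sum_a|\theta_aV_a|_{g_0}^2-\frac{3\epsilon}{q}.
\]
Apply $\pi_*$ and insert the result in \eqref{eq:increment}. Note that
\[
 \delta\,\pi_*\sum_a|\theta_aV_a|_{g_0}^2=\tr_{g'}g_0-\tr_{g''}g_0\leq\tr_gg_0-\tr_{g''}g_0 .
\]
The divergence term that appears is $\delta\Div'(\pi_*Y)$. It is supported in $M_1$, where $g''\leq2g$. Remove it by applying \eqref{eq:changeb} with the field $-\frac12\delta\,\pi_*Y$, at a cost $O'(\delta^2\cW)$. All remaining errors together are at most $C\delta\mu^{-4}\cW$. For large $\mu$ the reserve in \eqref{eq:reserve} absorbs them, and the loss $C\delta\mu^{-1}$ in \eqref{eq:reserve} is at most $\delta\epsilon$.
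\end{proof}

\section{Proof of the contraction theorem}\label{sec:contraction}
Repeating Proposition~\ref{prop:step} produces a curvature reserve wherever the gradient of the new function is large. Lemma~\ref{lem:cleanup} then spends this reserve to obtain a pointwise bound.

\begin{proposition}\label{prop:halving}
Let $(g_0,\Div)$ be a weighted metric with $g_0\geq g^F$. Let $Z\geq0$ be smooth and supported in $K_0$, with $|dZ|_{g_0}\leq L$, and let $\epsilon\in(0,\frac12]$. Then there are a weighted metric with $\hat g\geq g_0$ and a smooth function $\hat Z\geq0$ supported in $K_0$ such that, with $D$ as in \eqref{eq:D},
\[
 |d\hat Z|_{\hat g}\leq L/2,\qquad \hat Z\geq Z-20LD,\qquad \hat S\geq S-(5+10nL^2)\epsilon .
\]
\end{proposition}
\begin{proof}
Choose an integer $N\geq1/\delta_0$, and apply Proposition~\ref{prop:step} $N$ times in succession with $\delta=1/N$. Let $g$ be the final metric and $\bar Z$ the average of the $N$ functions $z^*$. Then $|\bar Z-Z_1|\leq2D$, so $Z_2=\varphi(\bar Z)$ is supported in $K_0$. The trace terms telescope, and $\tr_{g_0}g_0=n$. The metrics increase, and $\Phi$ is convex and nondecreasing. Hence the curvature is now at least
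\begin{equation}\label{eq:afterflow}
 S-(4+10nL^2)\epsilon+2C_0C_1\,\pi_*\Phi(|dZ_2|_g).
\end{equation}

Regard $U_a=\psi_a\exp(iZ_2)$ as a function on $M$, and put $L_1=C_0+2$. Then $(|dU_a|-L_1)_+^{5/2}\leq\Phi(|dZ_2|)$ on $\supp\psi_a$. Apply Lemma~\ref{lem:cleanup} in turn to the real and imaginary parts of all the $U_a$, with numbers $\eta$ whose sum is at most $\epsilon$. By Lemma~\ref{lem:tubes}(iv), the last term of \eqref{eq:afterflow} covers the other losses. We obtain $\hat g$ with the required curvature bound, and functions $U_a'$ with $|U_a'-U_a|\leq\frac12$ and $|dU_a'|_{\hat g}\leq6L_1$.

Near $K_0$, the function $U'=\sum_a\theta_a^2U_a'$ satisfies $|U'-\exp(iZ_2)|\leq\frac12$ and $|dU'|_{\hat g}\leq6L_1+4C_0^2$. Let $Z_3$ be the branch of $\arg U'$ with $|Z_3-Z_2|\leq1$. Then $|dZ_3|_{\hat g}\leq2|dU'|_{\hat g}\leq L/2$. The function $\hat Z=\varphi(Z_3)$, extended by zero, has the stated properties.
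\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Choose $\epsilon\leq\frac12$ with $2(5+10nL^2)\epsilon\leq\min k^F-\kappa$. This choice does not depend on $R$. Start with $g^F$, with $b=0$ and with $Z^0$. Given $Z^j$, apply Proposition~\ref{prop:halving} with $2^{-j}\epsilon$ in place of $\epsilon$, and let $Z^{j+1}$ be twice the resulting function. At every stage $S\geq\kappa$ and $|dZ^j|\leq L$. Moreover
\[
 2^{-j}Z^j\geq Z^0-20LC_2\sum_{i\geq0}2^{-i/2}\sqrt{\epsilon^{-1}\log(2^iq/\epsilon)} .
\]
Since $\log q\leq C_0R$, the subtracted quantity is $O(\sqrt R)$. Fix $R$ so large that it is at most $R/2$. Then $\pi_*Z^j\geq2^{j-1}R$ by Lemma~\ref{lem:tubes}(ii). Thus $\rho=Z^j/\pi_*Z^j$ is a partition of unity on the tubes, and $\pi_*|d\rho|\leq2^{2-j}qL/R$. This is at most $\varepsilon$ for large $j$.
\end{proof}

\section{Contraction of the classifying map}\label{sec:classifying}
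From now on $k^F>0$. Fix $\kappa$ with $0<\kappa<\min k^F$, and fix tubes for which Theorem~\ref{thm:contraction} holds. We construct a compact space $\cN$ that carries the classes of $BG$ and to which every partition of unity on the tubes maps $M$.

Let $\cG$ be the \'etale groupoid obtained by restricting $G$ to $\cT$. A \emph{$\cG$-structure} on a space is a principal $\cG$-bundle. It is given by an open cover $\{O_i\}$ and a cocycle $\gamma_{ij}:O_i\cap O_j\to\cG$. The space $B\cG\simeq BG$ classifies these structures up to concordance \cite{Hae71}, and $f$ classifies the canonical structure on $M$. By \cite{Moe98}, $H^*(BG;\Q)$ is the sheaf cohomology of $\cG$. Each $x\in H^*(BG;\Q)$ therefore assigns a natural \v Cech cohomology class to every $\cG$-structure on a compact Hausdorff space.

\subsection{A compact model}
Put $K=\supp\chi$. Let $\cP$ be the $q$-fold fiberwise join of $\pi:K\to M$. Its points are tuples $(\tilde x,w)=(\tilde x_i,w_i)_{i=1}^q$, where the $\tilde x_i\in K$ lie in one fiber of $\pi$ and $w$ is a probability vector. The point $\tilde x_i$ is disregarded when $w_i=0$.

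Sending $\tilde x_i$ to its transversal coordinate $t_i\in\bigsqcup_jT_j$ defines a continuous map from $\cP$ to the $q$-fold join of $\bigsqcup_jT_j$. Let $\cN'$ be obtained from $\cP$ by collapsing each connected component of each fiber of this map. By the monotone-light factorization theorem \cite[Chapter~VIII]{Why42}, $\cN'$ is compact and metrizable. The symmetric group $\Sym_q$ acts on $\cP$ and on $\cN'$, and we put
\[
 \cN=\cN'/\Sym_q .
\]
A partition of unity $\rho$ on the tubes assigns to each point of $M$ the unordered list of its preimages, weighted by $\rho$. This is a continuous section of $\cP/\Sym_q\to M$. Let $u_\rho:M\to\cN$ be the induced map. By convexity its homotopy class $u$ does not depend on $\rho$.

\begin{lemma}\label{lem:nerve}
\leavevmode
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item For every $x\in H^*(BG;\Q)$ there is a map $\phi:\cN\to Q$ to a finite polyhedron such that $f^*x$ lies in the image of $(\phi\circ u)^*$.
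\item If $G$ has torsion-free isotropy groups, then $f$ factors up to homotopy through $\phi\circ u$ for some such $\phi$. This also holds for the holonomy groupoid.
\end{enumerate}
\end{lemma}
\begin{proof}
On the open sets $O_i=\{w_i>0\}$ of $\cP$, the arrows $\gamma_{ij}=[\tilde x_i]^{-1}[\tilde x_j]$ form a cocycle. It represents the pullback of the canonical structure on $M$. The source of $\gamma_{ij}$ is $t_j$, and the source fibers of $\cG$ are discrete. So $\gamma_{ij}$ is constant on each collapsed set, and it descends to a continuous cocycle on $\cN'$. The resulting $\cG$-structure is $\Sym_q$-equivariant.

For (1), we use that the rational \v Cech cohomology of a quotient by a finite group is the invariant part of the cohomology \cite[Theorem~III.7.2]{Bre72}. The class that $x$ defines on $\cN'$ is invariant, so it comes from a class $\bar x$ on $\cN$. The pullbacks of $\bar x$ and $f^*x$ agree on $\cP$, and hence on $\cP/\Sym_q$. Restricting to a section gives $u^*\bar x=f^*x$. Every \v Cech class on $\cN$ is pulled back from a finite polyhedron.

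For (2), the stabilizer of a point of $\cN'$ acts on the fiber of the principal bundle through a finite subgroup of an isotropy group. It therefore acts trivially. The bundle is an \'etale space over $\cN'$, so it descends to a $\cG$-structure on $\cN$. The pullback of this structure by $u_\rho$ is the canonical one.

Embed $\cN$ in the Hilbert cube. The structure extends to a neighborhood, by induction over a finite closed cover $\{\cN_i\}$ on whose members the bundle has sections. Indeed, suppose that it has been extended near $A=\cN_1\cup\dots\cup\cN_{i-1}$. The given section over $A\cap\cN_i$ is a section of a sheaf, so it extends to a neighborhood of that set. It defines a map to $\cT$ there, which agrees near $A\cap\cN_i$ with the given map $\cN_i\to\cT$. As $\cT$ is a manifold, the two maps extend jointly to a neighborhood of $\cN_i$, and we glue.

We may take the neighborhood of $\cN$ to be the product of a finite polyhedron $Q$ with a Hilbert cube. Let $\phi$ be the projection to $Q$. The structure on $\cN$ is then concordant to the pullback of a structure on $Q$.
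\end{proof}

\begin{lemma}\label{lem:bernstein}
Let $\phi:\cN\to W$ be a map to a closed Riemannian manifold. There is a constant $C$ such that, for every $\rho$, the map $\phi\circ u_\rho$ is homotopic to a leafwise smooth map $\phi_\rho$ with $|d\phi_\rho|\leq C\,\pi_*|d\rho|$ along the leaves, for every metric on $F$.
\end{lemma}
\begin{proof}
Embed $W$ in a Euclidean space, and view $\phi$ as a function on $\cP$. Its Bernstein polynomials
\[
 \phi_l(\tilde x,w)=\sum_{|\alpha|=l}\binom l\alpha w^\alpha\,\phi(\tilde x,\alpha/l)
\]
are well defined on $\cP/\Sym_q$ and converge uniformly to $\phi$. Fix $l$ so large that the segments from $\phi$ to $\phi_l$ lie in a tubular neighborhood of $W$.

Locally on $M$, the section defined by $\rho$ is given by local inverses $\tilde x_i$ of $\pi$ with values in the interior of $K$, and by $w_i=\rho(\tilde x_i)$, with unused entries of weight zero. Along a plaque, the point $(\tilde x,\alpha/l)$ stays in one collapsed set. So the coefficients $\phi(\tilde x,\alpha/l)$ are constant along plaques, and only the factors $w^\alpha$ are differentiated. Composing with the nearest-point projection to $W$ gives $\phi_\rho$.
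\end{proof}

\subsection{The ambient metric}
The partition of unity also provides a nearly invariant transverse metric. This allows us to take an adiabatic limit on $M$ itself, without the Connes fibration. In the next statement, smoothness and weighted metrics are understood in the usual sense on $TM$.

\begin{proposition}\label{prop:ambient}
Let $\phi:\cN\to W$ be as in Lemma~\ref{lem:bernstein}. For every $\varepsilon>0$ there is a weighted Riemannian metric on $M$ with $S\geq\kappa/2$ for which $\phi\circ u$ is homotopic to a smooth $\varepsilon$-Lipschitz map.
\end{proposition}
\begin{proof}
Take $(g,b,\rho)$ from Theorem~\ref{thm:contraction}. Pull a fixed metric on $\cT$ back to $X^\circ$ by the transversal coordinate. This gives a metric $g^\cT$ on $\pi^*\nu$ that is parallel for the Bott connection $\nabla^{\mathrm B}$. On $K$ it is uniformly comparable with any fixed metric on $\nu$. Put
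\[
 g^\nu=\pi_*(\rho\,g^\cT),\qquad A=\tfrac12(g^\nu)^{-1}\nabla^{\mathrm B}g^\nu .
\]
Then $|A|\leq C\pi_*|d\rho|$, with $C$ independent of $\rho$ and $g$. We may thus assume that $|A|^2<\kappa/4$, and that $|d\phi_\rho|<\varepsilon/2$ along the leaves. Approximate $g$, $b$, $g^\nu$ and $\phi_\rho$, together with their leafwise derivatives up to order two, by objects that are smooth on $M$. We can do so keeping these bounds and $S>3\kappa/4$.

Choose a complement to $F$, and consider the metrics $g\oplus\tau^{-2}g^\nu$. Extend the one-form $b+\tr A$ by zero on the complement. In a foliation chart $(x,t)$, substitute $t=t_0+\tau t'$. As $\tau\to0$, the metrics converge smoothly, uniformly in $t_0$, to $g(x,t_0)+g^\nu(x,t_0)(dt',dt')$. The scalar curvature of this limit is
\[
 k_g-2\dv_g\tr A-|\tr A|^2-|A|^2 .
\]
The divergence of a leafwise one-form $b'$ for the limit metric is $\dv_gb'+\ip{\tr A}{b'}$. Hence the ambient weighted scalar curvature tends uniformly to $S-|A|^2>\kappa/2$. The transverse derivative of $\phi_\rho$ is $O(\tau)$, so a small $\tau$ gives the result.
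\end{proof}

For a section $\psi$ of a bundle with metric connection on the closed manifold $M$, integration by parts gives
\begin{equation}\label{eq:weighted}
 \int_M|\nabla\psi|^2+\frac{k^M}4|\psi|^2=\int_M\Bigl|\nabla\psi+\frac12b\otimes\psi\Bigr|^2+\frac S4|\psi|^2 .
\end{equation}

\begin{remark}
By \eqref{eq:weighted}, the conformal Laplacian of the metric in Proposition~\ref{prop:ambient} is positive when $m\geq3$. Rosenberg's vanishing theorem therefore recovers Theorem~\ref{thm:suyi}. The results below depend in addition on the Lipschitz bound.
\end{remark}

\section{Proof of the main theorem}\label{sec:mainproof}
\subsection{The spin case}
\begin{proposition}\label{prop:KO}
If $TM$ is spin, then $(\phi\circ u)_*[M]=0$ in $KO_m(Q)$ for every map $\phi:\cN\to Q$ to a finite polyhedron.
\end{proposition}
\begin{proof}
The double $W$ of a regular neighborhood of $Q$ in some $\R^{8l}$ is a closed spin manifold that retracts onto $Q$. It suffices to prove the vanishing in $KO_m(W)$. Write the class in $KO^{8l}(W\times W)\cong KO^0(W\times W)$ dual to the diagonal as $[E^+]-[E^-]$, and fix metric connections on $E^\pm$.

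Let $\phi_\varepsilon:M\to W$ be the map given by Proposition~\ref{prop:ambient}. Consider the Clifford-linear Dirac operators of $M$ twisted by $\phi_\varepsilon^*(E^\pm|_{W\times\{w\}})$, for $w\in W$. By the real families index theorem (\cite{AS71}, \cite[Section~III.16]{LM89}), the difference of the indices of these two families is the Poincar\'e dual of $\phi_{\varepsilon*}[M]$. The twisting curvatures are bounded by $C\varepsilon^2$, with $C$ independent of $\varepsilon$ and $w$. The Lichnerowicz formula and \eqref{eq:weighted} bound the squares of all these operators below by $\kappa/8-C\varepsilon^2$. For small $\varepsilon$ both families are invertible, so their indices vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and Theorem~\ref{thm:integral}]
Suppose first that $TM$ is spin. The assertion of Theorem~\ref{thm:integral} follows from Proposition~\ref{prop:KO} and Lemma~\ref{lem:nerve}(2). In general, apply the homological Chern character to Proposition~\ref{prop:KO} and use Lemma~\ref{lem:nerve}(1). This gives $\ip{\Ah(TM)\cup f^*x}{[M]}=0$ for every $x$. Since $\Ah(F)=\Ah(TM)\cup f^*\Ah(\nu_G)^{-1}$, all higher $\Ah$-genera vanish.

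Suppose next that $F$ is spin, so that $\nu$ is oriented. Let $\hat M$ be the bundle of rays in $\nu\oplus\R$. Its stable tangent bundle is the pullback of $F\oplus\nu\oplus\nu$, so $\hat M$ is a closed spin manifold. The Bott connection lifts $F$ to a foliation $\hat F$ whose leaves cover those of $F$, and $\hat F$ has leafwise positive scalar curvature.

The groupoid $\hat G$ of $\hat F$ is the action groupoid of $G$ on $\hat M$, and its isotropy groups are subgroups of those of $G$. The space $B\hat G$ is the sphere bundle of $\nu_G\oplus\R$ over $BG$. Collapsing the section at infinity gives a map $B\hat G\to\Th\nu_G$, which sends the $KO$-class of $\hat M$ to $[D_F]$. The first case thus gives $[D_F]=0$ when the isotropy groups are torsion-free. In general, let $U$ be the pullback of the rational Thom class to $B\hat G$. Integration along the fibers shows that the higher $\Ah$-genus of $(\hat M,\hat F)$ defined by $x\cup U$ is $\pm\ip{\Ah(F)\cup f^*x}{[M]}$. It vanishes by the first case.
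\end{proof}

\subsection{The case without a spin structure}
Here the Dirac operator is replaced by the following obstruction. It is derived in \cite{OAI26} from the theorem of Cecchini and Schick \cite[Theorem~1.14]{CS21}, which rests on the minimal slicings of Schoen and Yau \cite{ScY22}. We use it only for Theorem~\ref{thm:main}(2).

\begin{theorem}[\cite{CS21,OAI26}]\label{thm:torical}
For every $d\geq3$ and $\kappa'>0$ there is $\varepsilon>0$ with the following property. Let $(V,g)$ be a closed oriented Riemannian $d$-manifold. Suppose that, for some $l$ and some positive functions $\varrho_1,\ldots,\varrho_l$ on $V$, the metric $g+\sum_i\varrho_i^2\,dt_i^2$ on $V\times\mathbb T^l$ has scalar curvature at least $\kappa'$. Then every smooth $\varepsilon$-Lipschitz map $V\to S^d$ has degree zero.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose that $f_*[M]\ne0$. By Lemma~\ref{lem:nerve}(1), there is a map $\phi:\cN\to W$ to a closed manifold with $(\phi\circ u)_*[M]\ne0$ in $H_m(W;\Q)$. Choose $j\in\{1,2\}$ so that $d=m+j$ is odd. By Serre's finiteness theorem, every class in $H^d(W\times\mathbb T^j;\Q)$ has a nonzero multiple that is pulled back from $S^d$. So there is a fixed smooth map $W\times\mathbb T^j\to S^d$ whose composite with $(\phi\circ u)\times\mathrm{id}$ has nonzero degree.

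Use Proposition~\ref{prop:ambient} and a large flat metric on $\mathbb T^j$. This gives weighted metrics on $V=M\times\mathbb T^j$ with $S\geq\kappa/2$, together with maps $V\to S^d$ of nonzero degree and arbitrarily small Lipschitz constant. For such a metric $g$, \eqref{eq:weighted} gives $-4\Delta+k_g\geq\kappa/2$. Let $\varrho>0$ be a first eigenfunction of this operator on each component. The metric $g+\varrho^{4/l}\sum_{i=1}^ldt_i^2$ has scalar curvature
\[
 k_g-4\varrho^{-1}\Delta\varrho-\frac4l|d\log\varrho|^2,
\]
which is at least $\kappa/4$ for large $l$. This contradicts Theorem~\ref{thm:torical}.
\end{proof}

\end{document}
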